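\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{expl}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Bb}{\overline{\mathrm{B}}}
\newcommand{\Rch}{\mathrm{R}}
\newcommand{\sL}{\mathsf{L}}
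\newcommand{\sR}{\mathsf{R}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{On finite determinacy of small-time local controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine when small-time local controllability can be
recognized from a Taylor polynomial of the vector fields of a system. We prove
that a real analytic control-affine system remains small-time locally
controllable under all perturbations of sufficiently high order if and only if
it satisfies a condition of {\L}ojasiewicz type: there is $\kappa$ such that,
for every $t>0$ and some $\eps\in(0,t]$, the ball of radius $\eps^\kappa$ can be
reached in time at most $t$ without leaving the ball of radius $\eps$. For
bracket generating systems, a second inequality characterizes when the lack of
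controllability is equally robust. The proofs rest on a universal perturbation
by Lie brackets, which we construct from an invariant Gaussian measure on a free
nilpotent group. We also show that polynomial growth of the reachable sets,
which is known to be sufficient for finite determinacy, is not necessary.
\end{abstract}

\section{Introduction}
The classical tests for local controllability use very little information about
a system. Kalman's rank condition involves first derivatives at one point, and
its nonlinear successors involve finitely many Lie brackets at that point. When
a test of this kind succeeds, it typically applies to every system with the same
Taylor polynomial of some order. One then says that the controllability of the
system is finitely determined.

The finitely determined systems are thus the natural domain of pointwise
controllability theory, and two questions about them arise: i) which property of
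the reachable sets is equivalent to finite determinacy?, and ii) is it the
polynomial growth of these sets with respect to time? We answer both.

\paragraph*{Literature review}
A control-affine system $\cX=\{X_0,X_1,\ldots,X_m\}$, $m\ge1$, is a family of
vector fields defined near the origin of $\R^n$. Its controls take values in a
compact convex set $\fC\subset\R^m$ which contains $0$ in its interior. A
trajectory is an absolutely continuous solution of
\[
\dot x(t)=X_{\bu(t)}(x(t)),\qquad X_{\bu}=X_0+\sum_{i=1}^m u_iX_i,
\]
where $\bu:[0,T]\to\fC$ is measurable. The set of points reached from the origin
in time at most $t$ is denoted by $\Rch_\cX(\le t)$. The system is small-time
locally controllable (STLC) if $\Rch_\cX(\le t)$ is a neighborhood of the origin
for every $t>0$. We do not require the origin to be an equilibrium.

For real analytic systems, $\Rch_\cX(\le t)$ has nonempty interior for all $t>0$
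if and only if the Lie brackets of the vector fields span $\R^n$ at the origin
\cite{SJ}. For STLC, sufficient conditions were found by Sussmann \cite{Sus},
Agrachev and Gamkrelidze \cite{AG93}, and Krastanov \cite{Kra}, among others.
Beauchard and Marbach have recently obtained large families of necessary
conditions and a classification of brackets into good and bad ones
\cite{BM1,BM2,BM3}. Kawski \cite{Kaw88} discovered that variations with an
unbounded number of switchings can be indispensable. In view of such phenomena,
Agrachev \cite{Agr99} asked two questions, which are stated as conjectures in
\cite{Jaf}.

\begin{conjecture}\label{conj:jet}
If a real analytic system $\cX$ is STLC, then there is $N$ such that all real
analytic systems with the same Taylor polynomials of order $N$ at the origin are
STLC.
\end{conjecture}

\begin{conjecture}\label{conj:growth}
If a real analytic system $\cX$ is STLC, then there are $N$ and $C>0$ such that
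$\Bb(0,Ct^N)\subseteq\Rch_\cX(\le t)$ for all small $t>0$.
\end{conjecture}

The conclusion of Conjecture~\ref{conj:growth} is called the growth rate
condition of order $N$. It is closely tied to control variations
\cite{Fra,Kaw90}. The work closest to ours is that of Jafarpour \cite{Jaf}. He
proved that, at an equilibrium, the growth rate condition of order $N$ is
inherited by every real analytic system with the same Taylor polynomials of
order $N$. It is therefore sufficient for finite determinacy. We know of no
earlier converse. For germs of functions, the corresponding problem has a
complete solution: by the theorems of Kuiper, Kuo, and Bochnak and
{\L}ojasiewicz, a jet is topologically sufficient exactly when a {\L}ojasiewicz
inequality holds for the gradient \cite{Kuo,BL}.

To prove a converse, one has to construct a perturbation which destroys
controllability whenever it is not quantitatively robust. A similar role is
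played by small changes of the light cones in causality theory \cite{Haw}, and
by small changes of the control set under the inner pair condition of Colonius
and Kliemann \cite{CK}. These devices do not suffice here. For the system
$\dot x_1=u_1$, $\dot x_2=u_2$, $\dot x_3=x_2^2$, the trajectories along the
$x_1$-axis lie on the boundary of the reachable set however much one shrinks the
control set. To push them inside, one has to add a multiple of
$[X_2,[X_2,X_0]]$ to the drift. In general, the right direction depends on the
trajectory, whereas a single analytic perturbation has to serve all measurable
controls at all scales.

The following example shows that the converse cannot be stated in terms of the
growth rate condition.

\begin{expl}\label{ex}
Consider the system on $\R^6$, with $\fC=[-1,1]^2$, given by
\begin{align*}
\dot x_1&=x_2, & \dot x_2&=x_3, & \dot x_3&=u_1,\\
\dot x_4&=u_2, & \dot x_5&=x_2^4-x_4^4, & \dot x_6&=(3x_1x_3+x_2^2)^2-x_5.
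\end{align*}
We will see that this system is STLC, and that it remains so under all
perturbations of sufficiently high order. Nevertheless, for $t\le1$, its
reachable set $\Rch_\cX(\le t)$ contains no ball centered at the origin of radius
greater than $3t\,2^{-1/\sqrt t}$. The example is built on the competition
between the integrals of $x_1^2x_3^2$ and $x_2^4$ studied in \cite{BM2}, which we
use at its critical ratio.
\end{expl}

\paragraph*{Contributions}
Our main result, Theorem~\ref{thm:main}, is a necessary and sufficient condition
for finite determinacy. The radius of the reachable ball has to be compared with
the size of the trajectories used to reach it, rather than with their duration.
We call the resulting property the \emph{ball condition}. A real analytic system
satisfies the conclusion of Conjecture~\ref{conj:jet} if and only if it
satisfies the ball condition. The order of determinacy and the exponent in this
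condition bound each other linearly. Moreover, robustness under polynomial
perturbations implies robustness under all Lipschitz perturbations of
sufficiently high order.

Second, for bracket generating systems, we characterize finitely determined lack
of controllability (Theorem~\ref{thm:neg}). It is equivalent to the \emph{escape
condition} $\|x(T)\|\ge\max_t\|x(t)\|^\kappa$ along short trajectories from the
origin. A system which satisfies neither condition has perturbations of
arbitrarily high order of both kinds (Corollary~\ref{cor:tri}).

Third, we show that the converse of Jafarpour's theorem fails in a robust way.
There is a Taylor polynomial all of whose realizations are STLC, while none of
them satisfies a growth rate condition (Theorem~\ref{thm:growth}).

The main tool is a perturbation of arbitrarily high order, which we call the
\emph{narrowing} of a system. It is given by universal formulas in the Lie
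brackets. Every short loop of the narrowed system yields a ball of polynomial
size in the reachable set of the original one (Theorem~\ref{thm:narrow}). To
construct it, we arrange that the relative position of two trajectories in a
free nilpotent group evolves by a flow which preserves a Gaussian measure. This
requirement is linear in the control, and so it handles all controls at once.
The use of free nilpotent groups goes back to \cite{Sus,AG93}, and averages of
conjugated vector fields appear in \cite{AG93,Agr24}.

\paragraph*{Paper Organization}
Section~\ref{sec:sys} contains the definitions. In Section~\ref{sec:group}, we
recall the nilpotent approximation of flows and prove that the ball condition is
sufficient. The invariant measure is constructed in Section~\ref{sec:measure},
and the narrowing in Section~\ref{sec:narrow}. The main theorems are stated and
proved in Section~\ref{sec:main}. The appendices contain a standard estimate and
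the computations for Example~\ref{ex}.

\subsection{Notations and conventions}
The Euclidean norm is denoted by $\|\cdot\|$, and $\Bb(x,d)$ is the closed ball
with center $x$ and radius $d$. The \emph{amplitude} of a curve $x$ is
$\|x\|_\infty=\max_t\|x(t)\|$. Smooth means $\mathrm C^\infty$, and all systems
are at least locally Lipschitz. Since our statements are local, we multiply a
system, when convenient, by a cutoff function equal to $1$ near the origin. Its
flows are then globally defined and its speeds are bounded. The letters $C$ and
$c$ denote positive constants whose values may change.

We write $\cZ-\cX=O(\|x\|^k)$ if $Z_i-X_i=O(\|x\|^k)$ near the origin for all
$i$. If $k=N+1$, we call $\cZ$ a \emph{perturbation of $\cX$ of order higher than
$N$}. The perturbation is \emph{polynomial} if all the differences $Z_i-X_i$ are
polynomial. We use the following consequence of Brouwer's theorem:
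\begin{equation}\label{eq:brouwer}
\parbox{.85\textwidth}{if $\Phi:\Bb(x,d)\to\R^n$ is continuous and moves no point
by more than $d/2$, then its image contains $\Bb(x,d/2)$.}
\end{equation}

\section{Control-affine systems}\label{sec:sys}
Let $\Rch_\cX(\le t;\eps)$ be the set of points reached from the origin in time
at most $t$ by trajectories of amplitude at most $\eps$.

\begin{definition}[\textbf{Rank, ball, and escape conditions}]\label{def:cond}
Let $r,\kappa\in\N$.
\begin{enumerate}
\item A smooth system $\cX$ satisfies the \emph{rank condition of step $r$} if
the Lie brackets of $X_0,\ldots,X_m$ of lengths $1,\ldots,r$ span $\R^n$ at the
origin.
\item A system $\cX$ satisfies the \emph{ball condition of order $\kappa$} if,
for every $t>0$, there is $\eps\in(0,t]$ such that
\[
\Bb(0,\eps^\kappa)\subseteq\Rch_\cX(\le t;\eps).
\]
\item A system $\cX$ satisfies the \emph{escape condition of order $\kappa$} if
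there is $t>0$ such that every trajectory $x:[0,T]\to\R^n$ with $x(0)=0$ and
$T\le t$ satisfies
\[
\|x(T)\|\ge\|x\|_\infty^\kappa.
\]
\end{enumerate}
\end{definition}

\begin{rem}\label{rem:cond}
The ball and escape conditions become weaker as $\kappa$ increases. The ball
condition implies STLC. Since amplitudes are $O(t)$, the growth rate condition
of order $N$ implies the ball condition of order $N+1$. By \cite{SJ}, a real
analytic STLC system satisfies the rank condition of some step.
\end{rem}

\begin{definition}[\textbf{Almost loops}]
An absolutely continuous curve $y:[0,T]\to\R^n$ is a \emph{$(C_0,\mu)$-almost
trajectory} of $\cX$ if, for some measurable $\bu:[0,T]\to\fC$,
\[
\|\dot y(t)-X_{\bu(t)}(y(t))\|\le C_0\|y(t)\|^\mu\quad\text{for almost every }t.
\]
It is an \emph{almost loop} if, in addition, $y(0)=y(T)=0$ and $\|y\|_\infty>0$.
The system \emph{has almost loops of order $\mu$} if, for some $C_0$, it has
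$(C_0,\mu)$-almost loops of arbitrarily small duration.
\end{definition}

Having almost loops of order $\mu$ is clearly preserved by perturbations which
are $O(\|x\|^\mu)$.

\begin{lemma}[\textbf{Existence of almost loops}]\label{lem:loops}
Let $\mu\ge2$.
\begin{enumerate}
\item An STLC system has almost loops of every order.
\item A system which violates the escape condition of order $\mu+1$ has almost
loops of order $\mu$.
\item A system with almost loops of order $\mu$ violates the escape condition of
order $\mu-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regarding (i), there is $\bu\in\fC$ with $X_\bu(0)\ne0$, since otherwise no
trajectory leaves the origin. Following $X_\bu$ backwards from the origin for a
short time, we find a nonzero point of $\Rch_\cX(\le t)$ which $X_\bu$ brings
back to the origin in time at most $t$. This gives an exact loop of duration at
most $2t$.

Regarding (ii), there are trajectories $x$ from the origin, of arbitrarily small
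duration $T$, with $\|x(T)\|<\eps^{\mu+1}$, where $\eps=\|x\|_\infty>0$. Let
$\tilde x$ be the trajectory with the same control and with $\tilde x(T)=0$. By
Gronwall's inequality, $\|x-\tilde x\|_\infty\le2\eps^{\mu+1}$. As speeds are
bounded, $\|x\|\ge\eps/2$ on an interval $I$ of length $c\eps$. Let $\chi$ be the
continuous function which is $0$ before $I$, $1$ after $I$, and affine on $I$.
The curve $y=(1-\chi)x+\chi\tilde x$ begins and ends at the origin and solves the
differential equation outside $I$. On $I$, its defect is $O(\eps^\mu)$ and
$\|y\|\ge\eps/4$.

Regarding (iii), let $y$ be a short almost loop of amplitude $\eps$, and let $x$
be the trajectory from the origin with the same control. Then
$\|x-y\|_\infty\le C\eps^\mu$, and hence
$\|x(T)\|\le C\eps^\mu<(\eps/2)^{\mu-1}\le\|x\|_\infty^{\mu-1}$ for small $\eps$.
\end{proof}

\section{Free nilpotent groups and approximation of flows}\label{sec:group}
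Fix $r\in\N$, and let $\fg=\fg_1\oplus\cdots\oplus\fg_r$ be the free nilpotent
Lie algebra of step $r$ generated by $E_0,\ldots,E_m$. We choose a Euclidean norm
for which the layers $\fg_k$ are orthogonal, and an orthonormal basis adapted to
them. The $k$th layer of $b\in\fg$ is denoted by $b_k$. We identify the simply
connected group $G$ with $\fg$ by the exponential map. The product is written
$z\cdot z'$, the identity is $0$, and $z^{-1}=-z$. The dilation $\delta_s$
multiplies $\fg_k$ by $s^k$, and is an automorphism of both $\fg$ and $G$.

Let $\sL_b$ and $\sR_b$ be the left-invariant and right-invariant vector fields
equal to $b$ at the identity, and put $\sL_j=\sL_{E_j}$. By the
Baker--Campbell--Hausdorff formula, these vector fields are \emph{triangular}:
the $k$th layers of $\sL_b(z)-b$ and $\sR_b(z)-b$ are polynomials in
$z_1,\ldots,z_{k-1}$, linear in $(b_1,\ldots,b_{k-1})$, which vanish when
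$z_1=\cdots=z_{k-1}=0$. In particular, they are divergence free. For curves in
$G$, the product rule gives
\begin{equation}\label{eq:product}
\dot\gamma=\sL_\xi(\gamma),\quad \dot g=\sL_\omega(g)-\sR_\xi(g)
\quad\Longrightarrow\quad
\tfrac{d}{dt}(\gamma\cdot g)=\sL_\omega(\gamma\cdot g).
\end{equation}

The \emph{development} of a bounded measurable $\xi:[0,T]\to\fg$ is the solution
of $\dot\gamma=\sL_{\xi(t)}(\gamma)$ with $\gamma(0)=0$. The development of
$s^{-1}\delta_s\xi(t/s)$ is then $\delta_s\gamma(t/s)$. We say that $\xi$ has
\emph{size at most $\theta$} if $\int_0^T\|\xi_k\|\,dt\le\theta^k$ for all $k$. A
curve in $G$ is \emph{admissible} if $\dot z=\sL_{E_{\bu(t)}}(z)$, where
$E_\bu=E_0+\sum_iu_iE_i$ and $\bu(t)\in\fC$. Left translates of admissible curves
are admissible. So are their dilates by $\delta_s$, with the duration multiplied
by $s$.

Given a smooth system $\cX$, let $b\mapsto X[b]$ be the linear map which sends
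each bracket of $E_0,\ldots,E_m$ of length at most $r$ to the same bracket of
$X_0,\ldots,X_m$. The next estimate is a standard consequence of the
chronological expansion \cite{AS}. Its proof is recalled in
Appendix~\ref{app:flow}.

\begin{lemma}[\textbf{Estimate for flows}]\label{lem:flow}
Let $\cX$ be smooth. Suppose that $\xi$ and $\tilde\xi$ have size at most
$\theta\le1$, and that their developments end at the same point. Then the
solutions of $\dot x=X[\xi(t)](x)$ and $\dot x=X[\tilde\xi(t)](x)$ with a common
initial point end at distance at most $C\theta^{r+1}$ from each other. The
constant $C$ depends only on $\cX$ and $r$.
\end{lemma}

\begin{lemma}[\textbf{Maneuvers}]\label{lem:man}
There are an open set $\mathcal O\subset G$, a point $h\in\mathcal O$, extreme
points $\bu^1,\ldots,\bu^D$ of $\fC$, and continuous functions
$t_j:\mathcal O\to\R_{>0}$ with $\sum_jt_j\le1$, such that
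\[
(t_1(g)E_{\bu^1})\cdot\ldots\cdot(t_D(g)E_{\bu^D})=g,\qquad\forall g\in\mathcal O.
\]
\end{lemma}

\begin{proof}
Krener's theorem \cite{Kre} states the following. For a bracket generating
family on a manifold of dimension $D$, and any initial point, there are $D$
members of the family whose composed flows, as a function of the $D$ times, have
rank $D$ at some arbitrarily small positive times. We apply this to the fields
$\sL_{E_\bu}$ with $\bu$ extreme, noting that these $E_\bu$ span $\fg_1$, and use
the inverse function theorem.
\end{proof}

By dilation, every $g\in\delta_\lambda\mathcal O$ is reached from $0$ in time at
most $\lambda$ by a piecewise constant control whose switching times depend
continuously on $g$. We call this control the \emph{maneuver} for $g$. We fix
$c_0\in(0,1]$ such that $b\cdot h\cdot b'\in\mathcal O$ whenever
$\|b\|,\|b'\|\le c_0$.

Let $\Theta(x,b)$ be the time-one flow of $X[b]$ applied to $x$. If $\cX$
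satisfies the rank condition of step $r$, then $b\mapsto\Theta(0,b)$ is a
submersion at $b=0$. Hence there is a smooth map $\varphi$ near $(0,0)$ with
$\Theta(x,\varphi(x,x^*))=x^*$ and $\varphi(x,x)=0$. It follows that there is
$c_1>0$ such that, for $x$ near $0$, small $\lambda$, and
$x^*\in\Bb(x,c_1\lambda^r)$,
\begin{equation}\label{eq:section}
b=\delta_{1/\lambda}\varphi(x,x^*)\quad\text{satisfies}\quad
\|b\|\le c_0\quad\text{and}\quad\Theta(x,\delta_\lambda b)=x^*.
\end{equation}

\begin{theorem}[\textbf{Sufficiency of the ball condition}]\label{thm:suff}
Let $\cX$ be a smooth system satisfying the rank condition of step $r$ and the
ball condition of order $\kappa$. Then every locally Lipschitz perturbation $\cZ$
of $\cX$ of order higher than $r\kappa$ is STLC.
\end{theorem}

\begin{proof}
Let $t$ be small, and let $\eps\le t$ be given by the ball condition. Put
$\lambda=c\eps^\kappa$, where the constant $c$ is so small that the point
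$\bar x=\Theta(0,\delta_\lambda h^{-1})$ lies in $\Bb(0,\eps^\kappa)$. Fix a
control which steers $\cX$ from $0$ to $\bar x$ in time at most $t$ with
amplitude at most $\eps$. For $x^*\in\Bb(0,c_1\lambda^r)$, define $b$ by
\eqref{eq:section} with $x=0$, and follow this control by the maneuver for
$\delta_\lambda(h\cdot b)$.

Since $\delta_\lambda h^{-1}\cdot\delta_\lambda(h\cdot b)=\delta_\lambda b$,
Lemma~\ref{lem:flow} shows that the resulting trajectory of $\cX$ ends at
$x^*+O(\lambda^{r+1})$. Its amplitude is $O(\eps)$. By Gronwall's inequality, the
trajectory of $\cZ$ with the same control differs from it by
$O(\eps^{r\kappa+1})=o(\lambda^r)$. The endpoint of this trajectory is continuous
in $x^*$. By \eqref{eq:brouwer}, for small $t$,
$\Bb(0,c_1\lambda^r/2)\subseteq\Rch_\cZ(\le t+\lambda)$.
\end{proof}

\section{Invariant measures and shadowing}\label{sec:measure}
In this section we work on $G$, with a small parameter $a>0$. All exponents
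depend only on $m$ and $r$. How small $a$ has to be may also depend on $\fC$.

Given integers $n_1,\ldots,n_r\ge0$, put $\sigma_k=a^{-n_k}$ and
$\zeta_k=z_k/\sigma_k$. Let $\rho(z)=\rho_1(z_1)\cdots\rho_r(z_r)$ be the
probability density on $G$ for which $\zeta$ is a standard Gaussian vector. We
use the rings of polynomials
\[
\sP=\R[a,a^{-1}][z]=\R[a,a^{-1}][\zeta],\qquad \sP_0=\R[a][\zeta].
\]
Coordinate derivatives with respect to $z$ are denoted by $\partial_\alpha$.

\begin{lemma}[\textbf{Divergence equations}]\label{lem:div}
\leavevmode
\begin{enumerate}
\item There are differential operators $D_{\alpha j}$, whose coefficients are
real polynomials in $z_1,\ldots,z_{r-1}$, such that
$\partial_\alpha\psi=\sum_{j=0}^m\sL_j(D_{\alpha j}\psi)$ for every smooth
function $\psi$.
\item If $f\in\sP$ and $\int f\rho=0$, then
$f\rho=\sum_\alpha\partial_\alpha(q_\alpha\rho)$ for some $q_\alpha\in\sP$.
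\end{enumerate}
\end{lemma}

\begin{proof}
By triangularity, $\partial_\alpha=\sum_bc_{\alpha b}\sL_b$, where $b$ runs over
the basis of $\fg$ and the $c_{\alpha b}$ are polynomials in
$z_1,\ldots,z_{r-1}$. Taking divergences gives $\sum_b\sL_bc_{\alpha b}=0$, so
$\partial_\alpha\psi=\sum_b\sL_b(c_{\alpha b}\psi)$. Each $\sL_b$ is a linear
combination of nonempty products of $\sL_0,\ldots,\sL_m$. Grouping these products
by their first factor proves (i).

For (ii), expand $f$ in Hermite polynomials of $\zeta$. The constant term
vanishes. Every other Hermite polynomial, multiplied by $\rho$, is a derivative
of an element of $\sP\rho$.
\end{proof}

The next proposition is the central step of the paper.

\begin{proposition}[\textbf{Invariant Gaussian measure}]\label{prop:inv}
There are integers $n_1,\ldots,n_r\ge0$, elements $F_i(a)\in\fg$, and polynomials
$v_{ij}\in a^3\sP_0$, $0\le i,j\le m$, with the following properties. Each
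$F_i(a)$ is a Laurent polynomial in $a$ with first layer $E_i$, and the vector
fields
\[
V_i=\sL_i+\sum_{j=0}^mv_{ij}\sL_j-\sR_{F_i(a)}
\]
satisfy $\dv(\rho V_i)=0$.
\end{proposition}

\begin{proof}
We use induction on $r$. For $r=1$, take $n_1=0$, $F_i=E_i$, and $v_{ij}=0$.

Let $r\ge2$, and write $z=(\bar z,z_r)$. We mark with bars the objects given by
the induction hypothesis on the quotient $G/\fg_r$, which is free nilpotent of
step $r-1$. By triangularity, on $G$ we have
\[
\sL_i+\sum_j\bar v_{ij}\sL_j-\sR_{\bar F_i}
=\bar V_i+\sum_\beta f_{i\beta}(\bar z)\,\partial_\beta ,
\]
where $\beta$ runs over the coordinates of $\fg_r$ and $f_{i\beta}\in\bar\sP$.
Let $e_i\in\fg_r$ have the coordinates $e_{i\beta}=\int f_{i\beta}\bar\rho$,
which are Laurent polynomials in $a$. Define
\[
F_i=\bar F_i+e_i,\qquad W_i=\sL_i+\sum_j\bar v_{ij}\sL_j-\sR_{F_i}.
\]
Since $\sR_{e_i}=\sum_\beta e_{i\beta}\partial_\beta$ and
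$\dv(\bar\rho\bar V_i)=0$, we obtain, for any choice of $n_r$,
\[
\dv(\rho W_i)=\sum_\beta(f_{i\beta}-e_{i\beta})\,\bar\rho\;\partial_\beta\rho_r .
\]
By Lemma~\ref{lem:div}(ii) on the quotient,
$(f_{i\beta}-e_{i\beta})\bar\rho=\sum_\alpha\partial_\alpha(q_{i\alpha\beta}\bar\rho)$,
where $\alpha$ runs over the coordinates of $\bar z$ and
$q_{i\alpha\beta}\in\bar\sP$. By Lemma~\ref{lem:div}(i) on $G$,
\[
\dv(\rho W_i)=\sum_j\sL_j(\rho w_{ij}),\qquad\text{where}\quad
\rho w_{ij}=\sum_{\alpha,\beta}
D_{\alpha j}\bigl(q_{i\alpha\beta}\,\bar\rho\;\partial_\beta\rho_r\bigr).
\]

The coefficients of $D_{\alpha j}$ do not involve $z_r$. Therefore $w_{ij}$ is a
finite sum of terms $q\,(\partial^{\mathbf k}\rho_r)/\rho_r$ with $q\in\bar\sP$
and $|\mathbf k|\ge1$, in which neither $q$ nor the multi-index $\mathbf k$
depends on $n_r$. The quotient $(\partial^{\mathbf k}\rho_r)/\rho_r$ equals
$a^{n_r|\mathbf k|}$ times a real polynomial in $\zeta_r$. Hence
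$w_{ij}\in a^3\sP_0$ once $n_r$ is large enough. As $\dv(\psi\sL_j)=\sL_j\psi$,
the polynomials $v_{ij}=\bar v_{ij}-w_{ij}$ have the required properties.
\end{proof}

We fix these data and define
\[
F_\bu(a)=F_0(a)+(1-a)\sum_{i=1}^mu_iF_i(a),\qquad\bu\in\fC.
\]
The invariant measure prevents some trajectory from drifting away for a long
time. This way of using a Gaussian measure is familiar from Hamiltonian partial
differential equations \cite{Bou}.

\begin{proposition}[\textbf{Shadowing}]\label{prop:shadow}
There is $p_1\in\N$ such that, for every $p\in\N$, the following holds for small
$a$. First, $\|F_i(a)\|,\|F_\bu(a)\|\le a^{-p_1}$. Second, let
$y:[0,T]\to G$ solve
\[
\dot y=\sL_{F_{\bu(t)}(a)+w(t)}(y),\qquad
\bu(t)\in\fC,\quad\|w(t)\|\le2a^{p_1},\quad T\le3a^{-p}.
\]
Then there is a curve $g$ with $\|g(t)\|\le a^{-p_1}$ such that $y\cdot g$ is a
reparametrization of an admissible curve of duration at most $3T/2$.
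\end{proposition}

\begin{proof}
For each basis vector $b$ of $\fg$, the function $\sR_b\rho$ belongs to
$\sP\rho$ and has integral zero. By Lemma~\ref{lem:div},
$\sR_b\rho=\sum_j\sL_j(v_{bj}\rho)$ with $v_{bj}\in\sP$. Thus
$V_b=\sum_jv_{bj}\sL_j-\sR_b$ satisfies $\dv(\rho V_b)=0$. Choose $p_1$ larger
than all $n_k$ and than the orders of the poles of the $F_i$, and such that
$a^{p_1}v_{bj}\in a^3\sP_0$ for all $b$ and $j$.

Writing $w=\sum_bw^bb$, consider the time-varying vector field
\[
V=V_0+(1-a)\sum_{i=1}^mu_i(t)V_i+\sum_bw^b(t)V_b .
\]
Its flow preserves the measure $\rho\,dz$ wherever it is defined. Moreover,
\begin{equation}\label{eq:V}
V(t,z)=\sL_{\omega(t,z)}(z)-\sR_{F_{\bu(t)}(a)+w(t)}(z),\qquad
\omega(t,z)=E_{(1-a)\bu(t)}+v(t,z),
\end{equation}
with $v(t,z)\in\fg_1$. Let $d\ge1$ bound the degrees in $\zeta$ of all $v_{ij}$
and $v_{bj}$. Put
\[
\Lambda=a^{-1/(2d)},\qquad Q=\{\|\zeta\|\le\Lambda\},\qquad
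Q'=\{\|\zeta\|\le\Lambda/2\}.
\]
On $Q$, we have $\|v\|\le Ca^{5/2}\le a^2$ and $\|z\|\le a^{-p_1}$. The speed of
$V$ in the coordinates $\zeta$ is bounded on $Q$ by a fixed power $S$ of $1/a$.

We claim that some integral curve of $V$ stays in $Q$ on $[0,T]$. Otherwise,
every integral curve starting in $Q'$ spends time at least $\Lambda/(2S)$ in
$Q\setminus Q'$ before it first leaves $Q$. Integrating over the initial points
and using the invariance of the measure, we get
\[
\frac{\Lambda}{2S}\int_{Q'}\rho\;\le\;T\int_{G\setminus Q'}\rho\;\le\;
Ca^{-p}e^{-\Lambda^2/16}.
\]
The left side is bounded below by a power of $a$, and the right side decays
faster than every power of $a$. This proves the claim for small $a$.

Let $g$ be such an integral curve. By \eqref{eq:product} and \eqref{eq:V}, the
curve $y\cdot g$ has left-invariant velocity $\omega(t,g(t))$. We can write
$\omega=\varkappa E_{\bu'}$ with $\varkappa=1+O(a^2)$ and
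$\bu'=(1-a)\bu+O(a^2)$. Since $\fC$ is convex and contains a ball around $0$, we
have $\bu'\in(1-a)\fC+a\fC=\fC$. The time change with derivative $\varkappa$
completes the proof.
\end{proof}

The free term $w$ allows us to adjust the endpoints of $y$.

\begin{lemma}[\textbf{Steering with small inputs}]\label{lem:steer}
There is $p_2\in\N$ such that the following holds for all large $A$. Let
$T\ge A^{p_2}$, let $\xi:[0,T]\to\fg$ be measurable with $\|\xi\|\le A$, and let
$\|k'\|,\|k''\|\le A$. Then there is $w:[0,T]\to\fg$ with $\|w\|\le1/A$ for which
the equation
\[
\dot k=\sL_{\xi(t)+w(t)}(k)-\sR_{\xi(t)}(k)
\]
has a solution with $k(0)=k'$ and $k(T)=k''$.
\end{lemma}

\begin{proof}
We steer $k'$ to $0$ in $r$ phases. At the beginning of phase $j$, the layers
$k_1,\ldots,k_{j-1}$ vanish. If $k_j\ne0$, we apply the constant input
$w=-k_j/(A\|k_j\|)\in\fg_j$. By triangularity, the first $j-1$ layers remain zero
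and $\dot k_j=w$. Thus $k_j$ vanishes after time $A\|k_j\|$. The derivative of
each higher layer is a polynomial in $\xi$, $w$, and the preceding layers. By
induction, all layers and all durations are bounded by fixed powers of $A$.

The point $0$ is stationary for $w=0$. Time reversal replaces $(\xi,w)$ by
$(-\xi,-w)$, so the same argument steers $0$ to $k''$ at the end of the interval.
\end{proof}

\begin{theorem}[\textbf{Interior trajectories on the group}]\label{thm:group}
There is $p\in\N$, $p\ge p_1$, such that the following holds for small $a$. Let
$\gamma:[0,T]\to G$ be the development of
\[
\xi(t)=F_{\bu(t)}(a)+e(t),\qquad
\bu(t)\in\fC,\quad\|e(t)\|\le a^p,\quad a^{-p}\le T\le3a^{-p}.
\]
Then, for every $b$ with $\|b\|\le1$, there is an admissible curve from $0$ to
$\gamma(T)\cdot b$ of duration at most $2T$. Its control consists of a part
independent of $b$, followed by a maneuver which depends continuously on $b$.
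\end{theorem}

\begin{proof}
Put $\lambda=a^{-p_1-1}$ and $h_\lambda=\delta_\lambda h$. For small $a$,
\begin{equation}\label{eq:room}
b'\cdot h_\lambda\cdot b''\in\delta_\lambda\mathcal O
\qquad\text{whenever }\|b'\|,\|b''\|\le a^{-p_1}.
\end{equation}
Let $p_3=r(p_1+1)+1$, $A=a^{-p_3}$, and $p=p_2p_3$. Then
$\|h_\lambda\|\le A$, $\|\xi\|\le A$, and $T\ge A^{p_2}$.
Lemma~\ref{lem:steer} gives $w$ and $k$ with $k(0)=h_\lambda$ and
$k(T)=h_\lambda^{-1}$. By \eqref{eq:product}, the curve $y=\gamma\cdot k$ has
left-invariant velocity $F_\bu(a)+e+w$, and $\|e+w\|\le2a^{p_1}$.

Proposition~\ref{prop:shadow} now provides an admissible curve of duration at
most $3T/2$ from $h_\lambda\cdot g(0)$ to
$\gamma(T)\cdot h_\lambda^{-1}\cdot g(T)$. We precede it by the maneuver for
$h_\lambda\cdot g(0)$, and follow it by the maneuver for
$g(T)^{-1}\cdot h_\lambda\cdot b$. Both exist by \eqref{eq:room}. The endpoint is
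$\gamma(T)\cdot b$, and the duration is at most $3T/2+2\lambda\le2T$.
\end{proof}

\section{The narrowing of a control-affine system}\label{sec:narrow}
We now transfer Theorem~\ref{thm:group} to $\R^n$, at a scale which shrinks
rapidly as the state approaches the origin. Put
\[
\nu=2p(r+1)+2,\qquad s=a^\nu,
\]
and define
\[
\Pi_0(a)=s^{-1}\delta_sF_0(a),\qquad
\Pi_i(a)=(1-a)\,s^{-1}\delta_sF_i(a),\quad 1\le i\le m.
\]
The $k$th layer of $\Pi_i(a)$ contains only powers of $a$ with exponent at least
$\nu(k-1)-p$, and its first layer is $E_0$ or $(1-a)E_i$. Hence $\Pi_i$ is a
polynomial in $a$ with $\Pi_i(0)=E_i$. It depends only on $m$ and $r$.

\begin{definition}[\textbf{Narrowing}]
Let $\cX$ be a smooth system, let $\ell\in\N$, and put $a(x)=\|x\|^{2\ell}$. The
\emph{narrowing} $\cX^{[\ell]}$ is the system with the vector fields
\[
X^{[\ell]}_i(x)=X\bigl[\Pi_i(a(x))\bigr](x),\qquad 0\le i\le m.
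\]
\end{definition}

We have $\cX^{[\ell]}-\cX=O(\|x\|^{2\ell})$. If $\cX$ is real analytic or
polynomial, then so is $\cX^{[\ell]}$. For the rest of this section, $\cX$ is a
smooth system satisfying the rank condition of step $r$, and
\begin{equation}\label{eq:mu}
\mu=2\ell\nu(r+1)+1.
\end{equation}

\begin{lemma}[\textbf{One step}]\label{lem:step}
Let $C_0>0$, and let $x\ne0$ be sufficiently close to the origin. Put $a=a(x)$
and $d=a^{\nu(r+1)}$. Let $y:[0,H]\to\R^n$ be a $(C_0,\mu)$-almost trajectory of
$\cX^{[\ell]}$ with
\[
y(0)=x,\qquad a^{\nu-p}\le H\le3a^{\nu-p}.
\]
Then $\cX$ can be steered from any point of $\Bb(x,d)$ to any point of
$\Bb(y(H),d)$ in time at most $2H$.
\end{lemma}

\begin{proof}
All asymptotic estimates below are uniform as $x\to0$. We have
$\|y(t)-x\|\le CH$ and $a\le\|x\|$, so $a(y(t))=a\,(1+O(a^{\nu-p-1}))$.
Consequently, the $k$th layer of $\Pi_i(a(y(t)))-\Pi_i(a)$ is
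\[
O(s^{k-1}a^{\nu-2p-1})=o(s^{k-1}a^p).
\]
By the rank condition, the defect of $y$ can be written as $X[e'(t)](y(t))$,
where $e'$ is measurable and $\|e'\|\le C\|x\|^\mu\le Cs^{r+1}=o(s^{r-1}a^p)$.
Therefore
\[
\dot y=X[\hat\xi(t)](y),\qquad\hat\xi(t)=s^{-1}\delta_s\xi(t/s),
\]
where $\xi$ satisfies the hypotheses of Theorem~\ref{thm:group} with $T=H/s$.

Let $\gamma$ be the development of $\xi$. Dilating the curves of
Theorem~\ref{thm:group} by $\delta_s$, we obtain controls $\bu^b$, $\|b\|\le1$, of
duration at most $2H$, whose admissible curves end at
$\delta_s\gamma(T)\cdot\delta_sb$. The same point is the end of the development
of $\hat\xi$ followed by the constant $\delta_sb$ for unit time. Both of these
$\fg$-valued functions have size at most $\theta=Csa^{-2p}$. By the choice of
$\nu$, we have $\theta^{r+1}=O(s^ra^2)$. Lemma~\ref{lem:flow} shows that $\bu^b$
steers $\cX$ from $x$ to
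\[
\Theta(y(H),\delta_sb)+o(s^r).
\]
As $d=s^{r+1}$, the same is true for any initial point in $\Bb(x,d)$.

Fix such an initial point. For $x^*\in\Bb(y(H),c_1s^r)$, choose $b$ by
\eqref{eq:section}, with base point $y(H)$ and $\lambda=s$. The endpoint is then
a continuous function of $x^*$, equal to $x^*+o(s^r)$. By \eqref{eq:brouwer}, the
endpoints cover $\Bb(y(H),c_1s^r/2)$, which contains $\Bb(y(H),d)$.
\end{proof}

\begin{theorem}[\textbf{Loops of the narrowed system}]\label{thm:narrow}
For every $C_0>0$, there is $\tau>0$ with the following property. If
$\cX^{[\ell]}$ has a $(C_0,\mu)$-almost loop of duration $T\le\tau$ and amplitude
$\eps$, then
\[
\Bb\bigl(0,(2\eps)^\mu\bigr)\subseteq\Rch_\cX(\le2T;2\eps).
\]
In particular, if $\cX^{[\ell]}$ has almost loops of order $\mu$, then $\cX$
satisfies the ball condition of order $\mu$.
\end{theorem}

\begin{proof}
Let $y$ be the almost loop. Since $\eps=O(T)$, the second assertion follows from
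the first. We take $\tau$ so small that Lemma~\ref{lem:step} applies along $y$,
and that all flows of $\cX$ over times at most $2\tau$ are $2$-Lipschitz together
with their inverses.

Choose $t_*$ with $\|y(t_*)\|=\eps$, and let $(t_-,t_+)$ be the component of
$\{t\mid y(t)\ne0\}$ containing $t_*$. Put $H(t)=a(y(t))^{\nu-p}$, so that
$H(t)\le\|y(t)\|^2$. Speeds are bounded. Hence, for small $\tau$ and all
$t\in(t_-,t_+)$, the interval $[t-3H(t),t+3H(t)]$ lies in $(t_-,t_+)$, and on it
$H$ takes values between $\frac23H(t)$ and $\frac32H(t)$.

We first observe the following:
\begin{quote}
if $t_-<t'<t''<t_+$ and $t''-t'\ge H(t')$, then $\cX$ can be steered from $y(t')$
to $y(t'')$ in time at most $2(t''-t')$ inside $\Bb(0,3\eps/2)$.
\end{quote}
Indeed, if $t''-t'\le3H(t')$, we use Lemma~\ref{lem:step}. Otherwise, we use it
on $[t',t'+H(t')]$ and repeat the argument. This is possible because the
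remaining length exceeds $2H(t')\ge H(t'+H(t'))$. The process stops since $H$ is
bounded below on $[t',t'']$. Each step stays within $O(\eps^2)$ of a point of $y$.

Now put $t_1=t_*-2H(t_*)$. Then $H(t_1)\le t_*-t_1\le3H(t_1)$, and
Lemma~\ref{lem:step} applies on $[t_1,t_*]$ with
\[
d=a(y(t_1))^{\nu(r+1)},\qquad (\eps/2)^{\mu-1}\le d\le\eps^2 .
\]
Choose $t'$ near $t_-$ and $t''$ near $t_+$ such that
$\|y(t')\|,\|y(t'')\|\le d/4$, $t_1-t'\ge H(t')$, and $t''-t_*\ge H(t_*)$. We
concatenate three controls.
\begin{enumerate}
\item The control steering $y(t')$ to $y(t_1)$ steers the origin into
$\Bb(y(t_1),d)$.
\item From there, Lemma~\ref{lem:step} reaches every point of $\Bb(y(t_*),d)$.
\item The flow of the control steering $y(t_*)$ to $y(t'')$ maps
$\Bb(y(t_*),d)$ onto a set containing $\Bb(y(t''),d/2)$, and hence
$\Bb(0,d/4)$.
\end{enumerate}
The total duration is at most $2T$, and the amplitude is at most
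$3\eps/2+2d\le2\eps$. Finally, $d/4\ge(2\eps)^\mu$ for small $\eps$.
\end{proof}

The narrowing can be inverted up to any finite order.

\begin{lemma}[\textbf{Widening}]\label{lem:widen}
If $2\ell\ge r$, then there is a polynomial perturbation $\cY$ of $\cX$ which
satisfies the rank condition of step $r$, and for which
\[
\cY-\cX=O(\|x\|^{2\ell}),\qquad\cY^{[\ell]}-\cX=O(\|x\|^{\mu}).
\]
\end{lemma}

\begin{proof}
For any smooth $\cY$, the vector fields of $\cY^{[\ell]}-\cY$ are combinations of
brackets of length at most $r$, with fixed polynomial coefficients divisible by
$\|x\|^{2\ell}$. Their Taylor terms of degree $k$ vanish for $k<2\ell$. In
general, they depend only on the Taylor terms of $\cY$ of degree at most
$k-2\ell+r-1<k$. We can therefore solve successively for the homogeneous parts of
$\cY-\cX$ of degrees $2\ell,\ldots,\mu-1$. The rank condition of step $r$
involves only derivatives of order at most $r-1<2\ell$, and so it is preserved.
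\end{proof}

\section{The main theorems}\label{sec:main}
We can now characterize finite determinacy. Put $K=\nu(r+1)^2+2$, a number which
depends only on $m$ and $r$. Given an integer $N\ge0$, let $\ell(N)$ be the least
$\ell$ with $2\ell\ge\max\{r,N+1\}$. For this $\ell$, the exponent \eqref{eq:mu}
satisfies $\mu+1\le K(N+1)$.

\begin{theorem}[\textbf{Finitely determined controllability}]\label{thm:main}
Let $\cX$ be a smooth system satisfying the rank condition of step $r$. Then the
following statements are equivalent:
\begin{enumerate}
\item for some $N$, every polynomial perturbation of $\cX$ of order higher than
$N$ is STLC;
\item for some $N$, every locally Lipschitz perturbation of $\cX$ of order higher
than $N$ is STLC;
\item for some $\ell$, the system $\cX^{[\ell]}$ is STLC;
\item for some $\kappa$, the system $\cX$ satisfies the ball condition of order
$\kappa$.
\end{enumerate}
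Moreover, (iv) implies (ii) with $N=r\kappa$, and (i) implies (iv) with
$\kappa=K(N+1)$.
\end{theorem}

\begin{proof}
The implication (iv)$\Rightarrow$(ii) is Theorem~\ref{thm:suff}. Clearly (ii)
implies (i), and it implies (iii) for $2\ell>N$. The implication
(iii)$\Rightarrow$(iv) follows from Lemma~\ref{lem:loops}(i) and
Theorem~\ref{thm:narrow}.

Assume (i), and let $\ell=\ell(N)$. Let $\cZ$ be the sum of $\cX$ and the Taylor
polynomial of order $\mu$ of $\cX^{[\ell]}-\cX$. This is a polynomial
perturbation of order higher than $N$, so it is STLC. By
Lemma~\ref{lem:loops}(i), $\cZ$ has almost loops of order $\mu$. Since
$\cZ-\cX^{[\ell]}=O(\|x\|^\mu)$, so does $\cX^{[\ell]}$.
Theorem~\ref{thm:narrow} gives the ball condition of order $\mu\le K(N+1)$.
\end{proof}

For real analytic systems the rank condition need not be assumed, because it
follows from STLC (Remark~\ref{rem:cond}). We obtain the following.

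\begin{corollary}\label{cor:analytic}
A real analytic system satisfies the conclusion of Conjecture~\ref{conj:jet} if
and only if it satisfies the ball condition of some order.
\end{corollary}

\begin{theorem}[\textbf{Finitely determined lack of controllability}]\label{thm:neg}
Let $\cX$ be a smooth system satisfying the rank condition of step $r$. Then the
following statements are equivalent:
\begin{enumerate}
\item for some $N$, no polynomial perturbation of $\cX$ of order higher than $N$
is STLC;
\item for some $N$, no locally Lipschitz perturbation of $\cX$ of order higher
than $N$ is STLC;
\item for some $\kappa$, the system $\cX$ satisfies the escape condition of order
$\kappa$.
\end{enumerate}
Moreover, (iii) implies (ii) with $N=\kappa$, and (i) implies (iii) with
$\kappa=K(N+1)$.
\end{theorem}

\begin{proof}
If a perturbation of order higher than $\kappa$ is STLC, then $\cX$ has almost
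loops of order $\kappa+1$ by Lemma~\ref{lem:loops}(i). By
Lemma~\ref{lem:loops}(iii), it violates the escape condition of order $\kappa$.
Thus (iii) implies (ii), and (ii) clearly implies (i).

Let $\ell=\ell(N)$, and suppose that $\cX$ violates the escape condition of order
$\mu+1$. By Lemma~\ref{lem:loops}(ii), it has almost loops of order $\mu$. Let
$\cY$ be given by Lemma~\ref{lem:widen}. Then $\cY^{[\ell]}$ also has almost
loops of order $\mu$. By Theorem~\ref{thm:narrow}, the system $\cY$ satisfies the
ball condition, and so it is STLC. It is a polynomial perturbation of $\cX$ of
order higher than $N$. Hence (i) implies the escape condition of order
$\mu+1\le K(N+1)$.
\end{proof}

\begin{corollary}[\textbf{Trichotomy}]\label{cor:tri}
A smooth system $\cX$ satisfying the rank condition of some step has exactly one
of the following properties:
\begin{enumerate}
\item it satisfies the ball condition of some order;
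\item it satisfies the escape condition of some order;
\item for every $N$, it has two polynomial perturbations of order higher than
$N$, one satisfying a ball condition and the other an escape condition.
\end{enumerate}
In particular, every real analytic STLC system agrees, to any prescribed order,
with a real analytic system whose controllability is finitely determined.
\end{corollary}

\begin{proof}
The three properties exclude each other by Theorems~\ref{thm:main}
and~\ref{thm:neg}. Suppose that (i) and (ii) fail, and let $\ell=\ell(N)$. The
system $\cY$ in the proof of Theorem~\ref{thm:neg} satisfies a ball condition.
The system $\cZ$ in the proof of Theorem~\ref{thm:main} satisfies the escape
condition of order $\mu+1$. Indeed, otherwise $\cZ$ and $\cX^{[\ell]}$ would have
almost loops of order $\mu$, and Theorem~\ref{thm:narrow} would give (i). The
last assertion holds because an STLC system does not satisfy (ii).
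\end{proof}

\begin{rem}
The results extend to two other common definitions of STLC.
\begin{enumerate}
\item Agrachev \cite{Agr99} considers switching among finitely many vector
fields $f_0,\ldots,f_m$. Take $X_0$ to be their mean and $X_i=f_i-f_0$. The $f_j$
are then the fields $X_\bu$ at the vertices of a simplex $\fC$ with $0$ in its
interior. The theorems remain true if, in the definition of STLC, only piecewise
constant controls with values at the extreme points of $\fC$ are allowed. The
only step which needs attention is Theorem~\ref{thm:suff}. There the maneuver is
already of this type. The first control can be replaced by one of this type,
with an arbitrarily small uniform error in the trajectory, by the relaxation
theorem \cite[Chapter~8]{AS}.
\item The numbers $K$ and $r\kappa$ do not depend on $\fC$. Thus STLC with
arbitrarily small controls is finitely determined if and only if there is one
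$\kappa$ for which the ball condition holds with $\fC=[-\eta,\eta]^m$ for every
$\eta>0$.
\end{enumerate}
\end{rem}

By Remark~\ref{rem:cond}, Theorem~\ref{thm:main} contains the implication from
polynomial growth to finite determinacy, although with the order $r(N+1)$ in
place of the order $N$ obtained in \cite{Jaf}. Our last theorem shows that this
implication cannot be reversed.

\begin{theorem}[\textbf{Finite determinacy without polynomial growth}]\label{thm:growth}
\leavevmode
\begin{enumerate}
\item The system $\cX$ of Example~\ref{ex} satisfies the ball condition of order
$5$. For $t\le1$ and $\delta>3t\,2^{-1/\sqrt t}$, the point $(0,\ldots,0,-\delta)$
does not belong to $\Rch_\cX(\le t)$.
\item There are a polynomial system $\mathcal W$ on $\R^6$, with $W_0(0)=0$ and
$\fC=[-1,1]^2$, and an integer $M$ with the following property. Every smooth
system with the same Taylor polynomials of order $M$ as $\mathcal W$ is STLC, and
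none of them satisfies the growth rate condition of any order.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is proved in Appendix~\ref{app:ex}. It implies that $\cX$ satisfies the
rank condition of some step $r$. Choose $\ell$ with $2\ell>5r$, and put
$\mathcal W=\cX^{[\ell]}$ and $M=\mu$. A smooth system $\cZ$ with the same Taylor
polynomials of order $M$ as $\mathcal W$ is STLC by Theorem~\ref{thm:suff}.

Suppose that $\cZ$ satisfies the growth rate condition of order $N$. In the proof
of Lemma~\ref{lem:loops}(i), we can then follow $Z_\bu$ backwards for time
$ct^N$. For every small $t$, this gives a loop of $\cZ$ of duration at most $2t$
and amplitude at least $c't^N$, with $c'>0$. These loops are
$(C_0,\mu)$-almost loops of $\mathcal W$ for a fixed $C_0$. By
Theorem~\ref{thm:narrow}, $\Rch_\cX(\le4t)$ contains $\Bb(0,(2c't^N)^\mu)$, which
contradicts (i).
\end{proof}

\section{Conclusion}
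We have shown that finite determinacy of small-time local controllability is
equivalent to the ball condition and, under the rank condition, that finite
determinacy of its failure is equivalent to the escape condition. Both conditions
measure the reachable sets against the amplitude of trajectories. Their growth
with respect to time is a different invariant, which can be slower than every
power for all systems with a given Taylor polynomial.

Our results characterize the systems for which Conjecture~\ref{conj:jet} holds.
They do not assert that every real analytic STLC system is of this kind. The
constant $K$ is far from optimal, and it would be interesting to find the exact
relation between the order of determinacy and the exponent $\kappa$. It also
remains to be seen whether Theorem~\ref{thm:neg} holds without the rank
condition.

\appendix
\section{Proof of Lemma~\ref{lem:flow}}\label{app:flow}
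Let $x$ solve $\dot x=X[\xi(t)](x)$ on $[0,T]$, and regard vector fields as
differential operators. For a smooth function $f$,
\[
f(x(t))=f(x(0))+\sum_{k=1}^r\int_0^t\bigl(X[\xi_k(t')]f\bigr)(x(t'))\,dt'.
\]
Starting from a coordinate function $f$, we apply this identity repeatedly to
every integrand in which the sum of the layer indices is at most $r$. This gives
\[
f(x(T))=\sum_{j\ge0}\ \sum_{k_1+\cdots+k_j\le r}\ \int_{0<t_1<\cdots<t_j<T}
\bigl(X[\xi_{k_1}(t_1)]\cdots X[\xi_{k_j}(t_j)]f\bigr)(x(0))\,dt+\mathcal E .
\]
The remainder $\mathcal E$ is a sum of finitely many iterated integrals whose
layer indices add up to at least $r+1$. Thus $|\mathcal E|\le C\theta^{r+1}$.

Consider the free associative algebra on $E_0,\ldots,E_m$, truncated above degree
$r$. The main term is the value at
\[
S(T)=\sum_{j\ge0}\int_{0<t_1<\cdots<t_j<T}\xi(t_1)\cdots\xi(t_j)\,dt
\]
of the linear form $E_{i_1}\cdots E_{i_j}\mapsto(X_{i_1}\cdots X_{i_j}f)(x(0))$.
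Since $\dot S=S\xi$ and $S(0)=1$, we have $S(T)=\exp\gamma(T)$, where $\gamma$ is
the development of $\xi$. Hence the main terms for $\xi$ and $\tilde\xi$
coincide. \qed

\section{Proof of Theorem~\ref{thm:growth}(i)}\label{app:ex}
Write $y=x_1$ and $v=x_4$, so that $x_2=\dot y$ and $x_3=\ddot y$. Put
\[
f=3y\ddot y+\dot y^2,\qquad I=\int\dot y^4,\qquad J=\int f^2 .
\]

\paragraph*{The upper bound}
Consider a trajectory from the origin of duration $T\le t\le1$ with
$\dot y(T)=0$. Then $|y|,|\dot y|,|\ddot y|\le1$. For $\theta>0$,
\[
\tfrac{d}{ds}\bigl(|y|^\theta y\,\dot y^3\bigr)
=\theta|y|^\theta\dot y^4+|y|^\theta\dot y^2f .
\]
Integration and the Cauchy--Schwarz inequality give
$\int|y|^\theta\dot y^4\le\theta^{-2}J$. Next, let $\phi(y)$ be the truncation of
$y$ to $[-\eta,\eta]$. Integrating the derivative of $\phi(y)\dot y^3$, we find
\[
\int_{\{|y|<\eta\}}\dot y^4=-3\int\phi(y)\dot y^2\ddot y\le3\eta .
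\]
Therefore $I\le\theta^{-2}\eta^{-\theta}J+3\eta$. For $\theta=2\sqrt t$ and
$\eta=2^{-1/\sqrt t}$, this reads $I\le J/t+3\eta$. Since $x_5\le I$ throughout,
\[
x_6(T)\ge J-tI\ge-3t\,2^{-1/\sqrt t}.
\]

\paragraph*{The ball condition}
Fix $t>0$. For the moment, we ignore the bound on the controls. Let $\chi_0$ and
$\chi_1$ be smooth functions on $[0,\infty)$ such that $\chi_0$ vanishes near $0$
and equals $1$ on $[1,\infty)$, while $\chi_1$ equals $1$ on $[0,t/4]$ and
vanishes on $[t/3,\infty)$. For $\eta<t/4$, put
\[
y(s)=s^{3/4}\chi_0(s/\eta)\chi_1(s).
\]
On $[\eta,t/4]$ we have $f=0$, and by scaling the integral of $f^2$ over
$[0,\eta]$ does not depend on $\eta$. Thus $J$ is independent of $\eta$, whereas
$I\ge(3/4)^4\log(t/(4\eta))$. We fix $\eta$ so that $J<tI/2$.

If $y$ and $v$ are smooth and compactly supported in $(0,t)$, then
$x_1,\ldots,x_4$ vanish at time $t$, and
\[
(x_5,x_6)(t)=\Bigl(\int(\dot y^4-v^4)\,ds,\ \
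J-\int(t-s)(\dot y^4-v^4)\,ds\Bigr).
\]
Our function $y$ contributes a positive multiple of $(1,-m_0)$, with $0<m_0<t$.
A nonzero $v$ supported in $(0,t-m_0)$ contributes a positive multiple of
$(-1,m_+)$ with $m_+>m_0$. A nonzero $v$ supported in $(t-m_0,t)$ contributes a
positive multiple of $(-1,m_-)$ with $m_-<m_0$. These contributions add, each can
be multiplied by any nonnegative number, and the three vectors positively span
$\R^2$. Hence every bounded set of values of $(x_5,x_6)(t)$ is attained with
uniformly bounded controls.

On $[t,2t]$, we steer the controllable linear subsystem $(x_1,\ldots,x_4)$ to any
point of its unit ball with uniformly bounded controls. This acts on $(x_5,x_6)$
by the map $(x_5,x_6)\mapsto(x_5,x_6-tx_5)$ followed by a bounded translation,
for which we can compensate on $[0,t]$. Thus the unit ball of $\R^6$ is reached
at time $2t$ with controls and amplitudes bounded by a constant $C_t$.

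The equations are invariant when the controls and $x_1,\ldots,x_4$ are multiplied
by $\lambda$, and $x_5,x_6$ by $\lambda^4$. For small $\lambda$, the scaled
controls take values in $[-1,1]^2$, and so
$\Bb(0,\lambda^4)\subseteq\Rch_\cX(\le2t;C_t\lambda)$. With $\eps=C_t\lambda$, we
have $\eps\le t$ and $\eps^5\le\lambda^4$ for small $\lambda$. This is the ball
condition of order $5$. \qed

\end{document}
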